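\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm,geometry,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\bB}{{\mathbb B}}
\newcommand{\bL}{{\mathbb L}}
\newcommand{\Qp}{{\mathbb Q_p}}
\newcommand{\Zp}{{\mathbb Z_p}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\OX}{{\widehat{\mathcal O}_X}}
\newcommand{\OC}{{\mathcal O\mathbb C}}
\newcommand{\dR}{{\mathrm{dR}}}
\newcommand{\et}{{\mathrm{\acute et}}}
\newcommand{\proet}{{\mathrm{pro\acute et}}}
\newcommand{\at}{{\mathrm{at}}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Fil}{{\mathrm{Fil}}}
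\newcommand{\End}{{\mathrm{End}}}
\newcommand{\Hom}{{\mathrm{Hom}}}
\newcommand{\GL}{{\mathrm{GL}}}
\newcommand{\SL}{{\mathrm{SL}}}
\newcommand{\id}{{\mathrm{id}}}
\newcommand{\rH}{{\mathrm H}}

\begin{document}
\title{A Weil--Atiyah theorem for generalised representations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a smooth projective variety over a finite extension of $\Qp$. We prove that every generalised representation on $X_{\proet}$ is a quotient of one coming from a $\Qp$-local system, and that it is a direct summand of such a one if and only if it lifts to $\bB_{\dR}^+/t^2$. No condition is put on the dimension, the reduction, the rank or the Sen operator. As an application, a graded Higgs bundle is a direct summand of the Higgs bundle of a de Rham local system exactly when its Atiyah class vanishes. On a smooth affinoid, the same criterion holds with continuous representations of the \'etale fundamental group.
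\end{abstract}

\tableofcontents

\section{Introduction}

The $p$-adic Simpson correspondence of Faltings \cite{Fal} and Heuer \cite{Heu} relates Higgs bundles to generalised representations, that is, to vector bundles over $\OX$ on the pro-\'etale site. Over a discretely valued field the correspondence becomes canonical \cite{LZ}, \cite{MW-a}. Min--Wang \cite{MW-b} used it to attach a generalised representation to every rational Hodge--Tate crystal on a semi-stable formal scheme, or equivalently to every enhanced log Higgs bundle. For the stacky approach and for the deformation over $\bB_{\dR}^+$, see \cite{AHLB} and \cite{GMW}.

Generalised representations were introduced in order to study the bundles $\bL\otimes\OX$ attached to local systems $\bL$, and the results above do not say how much larger the first class is than the second. For representations of the geometric fundamental group of a curve, Faltings asked whether semi-stability in degree zero is the only condition. Xu \cite{Xu} described the essential image in terms of reductions of Higgs bundles. Recently, Xu--Zhu \cite{XZ} realised the semi-stable Higgs bundles of rank two and degree zero with non-zero nilpotent Higgs field, for a suitable lifting of the curve.

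Complex geometry has an older answer of a different kind, in which stability plays no role. By Weil \cite{Wei} and Atiyah \cite{Ati}, a vector bundle on a compact Riemann surface comes from a local system if and only if a first order obstruction vanishes. In this paper we prove a $p$-adic theorem of this kind, up to direct summands and in every dimension. We allow all $\Qp$-local systems in the sense of de Jong \cite{dJ}, such as the Gross--Hopkins local system on projective space \cite{GH}, which has no $\Zp$-lattice.

\subsection{Main results}

Let $K$ be a finite extension of $\Qp$. For a smooth rigid space $X$ over $K$, put $\bB_n=\bB_{\dR}^+/t^n$. A {\bf $\bB_n$-local system} is a finite locally free $\bB_n$-module on $X_{\proet}$. For $n=1$ this is a generalised representation.

\begin{thm}\label{Intro-main}
Let $X$ be smooth and projective over $K$, let $n\geq1$, and let $M$ be a $\bB_n$-local system on $X$.

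$(1)$ There is a $\Qp$-local system $\bL$ on $X$ with a surjection $\bL\otimes\bB_n\to M$.

$(2)$ $M$ is a direct summand of $\bL\otimes\bB_n$ for some $\Qp$-local system $\bL$ on $X$ if and only if $M$ lifts to a $\bB_{2n}$-local system.
\end{thm}

Every $\bL\otimes\OX$ lifts to all orders, and even to the Fargues--Fontaine curve. The theorem says that its direct summands are subject to the first order condition alone. If $X$ has a semi-stable model, the case $n=1$ applies to every rational Hodge--Tate crystal through the functor of \cite{MW-b}.

The criterion is explicit when the Sen operator is semi-simple with integral eigenvalues. A {\bf graded Higgs bundle} is a vector bundle $H=\oplus_iH^i$ on $X$ with a Higgs field $\theta$ such that $\theta(H^i)\subset H^{i-1}\otimes\Omega^1_X$. It defines a generalised representation $V(H)$ and an Atiyah class
\[\at(H,\theta)\in\mathbb H^2\big(X,(\End(H)\otimes\Omega^\bullet_X,[\theta,-])\big),\]
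both recalled in Subsection \ref{SSec-Atiyah}.

\begin{thm}\label{Intro-Higgs}
Let $X$ be smooth over $K$ and either projective or affinoid. For a graded Higgs bundle $(H,\theta)$ on $X$, the following are equivalent:

$(1)$ $\at(H,\theta)=0$.

$(2)$ $V(H)$ is a direct summand of $\bL\otimes\OX$ for some $\Qp$-local system $\bL$.

$(3)$ $(H,\theta)$ is a direct summand of $\gr D_{\dR}(\bL)$ for some de Rham $\Qp$-local system $\bL$.

\noindent If $X$ is affinoid, one can choose $\bL$ in $(3)$ with a $\Zp$-lattice.
\end{thm}

\begin{cor}\label{Intro-cor}
$(1)$ On a geometrically connected projective curve, these conditions hold if and only if every direct summand of the Higgs bundle $(H,\theta)_{\bar K}$ has degree zero.

$(2)$ On an affinoid curve, they hold for every graded Higgs bundle.

$(3)$ On a projective variety, they hold for every graded Higgs bundle which is polystable over $\bar K$ and has vanishing rational Chern classes.
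\end{cor}

\begin{rmk}
We do not control the complementary summand, and we do not answer the question of Faltings recalled above. In the projective case one cannot ask for a $\Zp$-lattice. For instance, on $\mathbb P^1$ the bundle $\cO(-1)\oplus\cO(1)$ with $\theta:\cO(-1)\xrightarrow{\sim}\cO(1)\otimes\Omega^1$ satisfies Corollary \ref{Intro-cor} $(1)$, while all $\Zp$-local systems on $\mathbb P^1$ have zero Higgs field.
\end{rmk}

The proof has two steps. We first use jets to write $M$ as a quotient of a $\bB_{\dR}^+$-lattice $\Lambda$ in a $\bB_{\dR}$-local system pulled back from $K$. We then show that every such lattice is a direct summand of some $\bL\otimes\bB_{\dR}^+$ (Theorem \ref{Thm-admissible}). As in the proof of the Colmez--Fontaine theorem in \cite{FF}, the local system $\bL$ is obtained by modifying a bundle on the Fargues--Fontaine curve. The difficulty is that the modification must be semi-stable at every point of $X$, classical or not, whereas period domains are almost never proper \cite{Rap}. We place $\Lambda$ generically inside a bundle of large rank and rule out all destabilising quotients by counting parameters. A second modification makes the construction Galois equivariant.

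Several ideas are borrowed. The use of generic modifications goes back to Narasimhan--Ramanan \cite{NR}, and the parameter count is in the spirit of the dimension formula for Newton strata in \cite{CS}. Lemma \ref{Lem-splitting} is a sheaf version of the weak lifting of modules in \cite{ADS}.

\subsection{Notations}

Let $C$ be the completion of $\bar K$, let $G_K$ be the absolute Galois group of $K$, and let $\chi$ be the cyclotomic character. We write $B^+=B_{\dR}^+(C)\supset\bar K$ and $B_n=B^+/t^n$. On $X_{\proet}$ we write $\bB^+=\bB_{\dR}^+$ and $\bB=\bB_{\dR}$. The element $t$ only exists over $X_C$, but the submodules $t^i\bB^+\cong\bB^+(i)$ of $\bB$ are defined over $X$. All rigid spaces are smooth, separated and quasi-compact.

A {\bf weight module} is a finite dimensional $K$-vector space with a continuous linear action of $\mathrm{Gal}(K(\mu_{p^\infty})/K)$. It is {\bf of Tate type} if it is a direct sum of $K(i)$'s. We view representations of $G_K$ as sheaves on $X_{\proet}$.

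\subsection{Organizations}

Section 2 treats liftings and the Atiyah class. Section 3 constructs the lattices, and Section 4 realises them inside local systems. The main results are proved in Section 5.

\section{Liftings of generalised representations}

\subsection{Period sheaves}

Let $I$ be the kernel of $\cO\bB_{\dR}^+\to\OX$, and put
\[\cO_n=\Fil^0\cO\bB_{\dR}/\Fil^n\cO\bB_{\dR},\qquad\OC=\cO_1.\]
By \cite[Proposition 6.10, Corollary 6.15]{Sch}, over the perfectoid cover of a toric chart we have
\begin{equation}\label{Equ-local}
\cO\bB_{\dR}^+=\bB^+[[Z_1,\dots,Z_d]],\qquad\cO_n=\bB_n[Y_1,\dots,Y_d],
\end{equation}
where $Z_i=T_i-[T_i^\flat]$ and $Y_i=Z_i/t$. Let $\lambda:X_{\proet}/X_C\to X_{C,\et}$ be the projection. We use the following form of the Simpson correspondence, proved for local systems in \cite[Theorem 2.1]{LZ}.

\begin{thm}[\emph{\cite[Section 3]{MW-a}}]\label{Thm-Simpson}
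The functor $V\mapsto\cH(V)=\lambda_*(V\otimes\OC)$ is an equivalence from generalised representations on $X$ to $G_K$-equivariant Higgs bundles on $X_C$, with Higgs field valued in $\Omega^1_X(-1)$. The natural map $\cH(V)\otimes\OC\to V\otimes\OC$ is an isomorphism of Higgs modules.
\end{thm}

Since $\mathrm R\lambda_*\OC=\cO_{X_C}$ by \cite[Proposition 6.16]{Sch}, we also have $\mathrm R^i\lambda_*(V\otimes\OC)=0$ for $i>0$. By (\ref{Equ-local}), the Higgs complex of $V\otimes\OC$ is a resolution of $V$.

\subsection{Liftings and direct summands}

We call a $\bB^+$-module {\bf elementary} if locally it is a direct summand of a finite direct sum of $\bB_j$'s.

\begin{lem}\label{Lem-elementary}
The kernel of a surjection $P\to F$ from a $\bB^+$-local system to an elementary module is a $\bB^+$-local system.
\end{lem}
\begin{proof}
Work locally, and choose an exact sequence $0\to P'\to P'\to F\oplus F'\to0$ with $P'$ finite free. Compare it, by Schanuel's lemma, with the surjection $P\oplus P'\to F\oplus F'$ given by $P\to F$ and $P'\to F'$. This shows that the kernel of $P\to F$ is a direct summand of a finite free module. Such a summand is locally free modulo $t$, hence locally free by $t$-adic completeness.
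\end{proof}

\begin{lem}\label{Lem-splitting}
Let $M$ be a $\bB_n$-local system.

$(1)$ If $M$ is a direct summand of a $\bB_n$-local system which lifts to $\bB_{2n}$, then $M$ lifts to $\bB_{2n}$.

$(2)$ Let $\widetilde M$ be a lifting of $M$ to $\bB_{2n}$, and let $\pi:\Lambda\to\widetilde M$ be a surjection from a $\bB^+$-local system. Then $M$ is a direct summand of $\Lambda'/t^n$ for a $\bB^+$-local system $\Lambda'$ with $\Lambda'[1/t]=\Lambda[1/t]$.
\end{lem}
\begin{proof}
$(1)$ Write $N/t^n=M\oplus M'$ with $N$ a $\bB_{2n}$-local system, so that $t^nN=M(n)\oplus M'(n)$. The quotient by $M'(n)$ of the preimage of $M$ in $N$ is an extension of $M$ by $M(n)$, on which $t^n$ induces the obvious isomorphism. It is therefore a $\bB_{2n}$-local system.

$(2)$ Put $\Lambda''=\ker(\pi)+t^n\Lambda$. Locally, $\pi$ lifts to a surjection onto a free module. This gives a decomposition $\Lambda=\Lambda_1\oplus\Lambda_2$ with $\widetilde M=\Lambda_1/t^{2n}$ and $\pi(\Lambda_2)=0$. Then $\Lambda''=t^n\Lambda_1\oplus\Lambda_2$ and
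\[\Lambda''/t^n\Lambda''=t^n\Lambda_1/t^{2n}\Lambda_1\oplus\Lambda_2/t^n\Lambda_2.\]
The two summands are the images of $t^n\Lambda$ and of $\ker(\pi)$, so the decomposition is global. The map $\pi$ identifies the first one with $t^n\widetilde M=M(n)$. Take $\Lambda'=t^{-n}\Lambda''$.
\end{proof}

\subsection{The Atiyah class}\label{SSec-Atiyah}

Let $(H,\theta)$ be a graded Higgs bundle. We denote by $V(H)$ the generalised representation corresponding to $\oplus_iH^i_C(-i)$ under Theorem \ref{Thm-Simpson}. The functor $V$ is fully faithful, by Tate's computation of $C(i)^{G_K}$. For a de Rham local system $\bL$, taking $\gr^0$ of the comparison isomorphism gives
\begin{equation}\label{Equ-dR}
\bL\otimes\OX\cong V(\gr D_{\dR}(\bL)).
\end{equation}

Choose a finite affinoid cover $\{U_\alpha\}$ of $X$ and connections $\nabla_\alpha$ on $H|_{U_\alpha}$ preserving the grading. They need not be flat. The sections
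\[a_{\alpha\beta}=\nabla_\alpha-\nabla_\beta\in\End(H)\otimes\Omega^1_X,\qquad b_\alpha=\nabla_\alpha\theta+\theta\nabla_\alpha\in\End(H)\otimes\Omega^2_X\]
form a $2$-cocycle in the total \v Cech complex of $\End(H)\otimes\Omega^\bullet_X$. Its class is the {\bf Atiyah class} $\at(H,\theta)$. It does not depend on the choices or on the grading.

By a {\bf quantisation} of $(H,\theta)$, we mean a lifting $\widetilde H$ of $H$ to a vector bundle over $\cO_X[t]/t^2$ with a $K[t]$-linear map $\partial:\widetilde H\to\widetilde H\otimes\Omega^1_X$ lifting $\theta$, such that $\partial(fs)=f\partial(s)+ts\otimes df$ and $\partial^2=0$. Locally $\partial=\theta+t(\nabla_\alpha-u_\alpha)$, and the gluing maps are of the form $1+tv_{\alpha\beta}$. The conditions on $(u_\alpha,v_{\alpha\beta})$ say exactly that its coboundary is $(a_{\alpha\beta},b_\alpha)$. So a quantisation exists if and only if $\at(H,\theta)=0$.

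\begin{dfn}
A $\bB_n$-local system $M$ is {\bf framed} by a weight module $D$ if there are a line bundle $A$ on $X$ and a surjection of $\cO_n$-modules
\[D\otimes_KA^{-1}\otimes_{\cO_X}\cO_n\to M^\vee\otimes_{\bB_n}\cO_n.\]
\end{dfn}

\begin{prop}\label{Prop-Atiyah}
$V(H)$ lifts to $\bB_2$ if and only if $\at(H,\theta)=0$. In this case, if $X$ is projective or affinoid, some lifting is framed by a weight module of Tate type.
\end{prop}
\begin{proof}
Let $\widetilde V$ be a lifting. By the vanishing of $\mathrm R^1\lambda_*$, the sheaf $\lambda_*(\widetilde V\otimes\cO_2)$ is a vector bundle lifting $H_C$ over $\lambda_*\cO_2=\cO_X\widehat\otimes_KB_2$ (see \cite[Section 3.1]{LZ} for this ring). The connection $\nabla$ of $\cO\bB_{\dR}$ gives it an operator $t\nabla$ lifting $\theta$. As above, $(a_{\alpha\beta},b_\alpha)$ becomes a coboundary after applying $\widehat\otimes_KC$ to the \v Cech complex. A continuous $K$-linear retraction $C\to K$ then shows that $\at(H,\theta)=0$.

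Conversely, assume that $\at(H,\theta)=0$. Taking homogeneous components, we may assume that $u_\alpha$ preserves each $H^i$ and that $v_{\alpha\beta}(H^i)\subset H^{i+1}$. Give $H^i$ degree $-i$ and $t$ degree $1$. Then the quantisation $\widetilde H=\oplus_k\widetilde H_k$ is graded and $\partial$ has degree $1$. Let $G_K$ act on $\widetilde H_k$ through $\chi^k$, and consider
\[\mathcal M=\widetilde H\otimes_{\cO_X[t]/t^2}\cO_2,\qquad\partial\otimes1+1\otimes t\nabla:\mathcal M\to\mathcal M\otimes\Omega^1_X(-1).\]
This operator is equivariant and $\bB_2$-linear, and its square is zero. The resulting complex is an extension of the Higgs complex of $V(H)\otimes\OC$ by its Tate twist. Hence the kernel $\widetilde V$ is an extension of $V(H)$ by $V(H)(1)$ on which $t$ induces the obvious isomorphism. So $\widetilde V$ is a lifting. The map $\widetilde V\otimes\cO_2\to\mathcal M$ is an isomorphism, as it is so modulo $t$. Finally, choose $A$ such that $\widetilde H^\vee\otimes A$ is generated by finitely many homogeneous global sections. Their $K$-span is of Tate type and frames $\widetilde V$.
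\end{proof}

\section{Resolutions by lattices}

By a {\bf lattice} in $D\otimes_K\bB$, we mean a $\bB^+$-local system $\Lambda\subset D\otimes_K\bB$ with $\Lambda[1/t]=D\otimes_K\bB$. In this section, we show that every $\bB_n$-local system on a projective variety is a quotient of such a lattice, for some weight module $D$.

\begin{lem}\label{Lem-framed}
If $X$ is projective, every $\bB_n$-local system $M$ is framed by a weight module.
\end{lem}
\begin{proof}
Put $\cH=\cH(M^\vee/t)$. Choose a line bundle $A$ on $X$ such that $\cH\otimes A$ is globally generated and $\rH^1(X_C,\cH\otimes A)=0$. Let
\[\Gamma=\rH^0(X_{\proet}/X_C,M^\vee\otimes A\otimes\cO_n).\]
The graded pieces of this sheaf for the $t$-adic filtration have no $\rH^1$. So $\Gamma$ is a finite free $B_n$-module with $\Gamma/t=\rH^0(X_C,\cH\otimes A)$.

The semi-linear action of $G_K$ on $\Gamma$ is continuous. Indeed, restriction to the perfectoid covers of finitely many toric charts embeds $\Gamma$ into a Banach $B_n$-module of sections of bounded degree in the $Y_i$, on which the Galois groups of the covers act continuously. A submodule of finite length of a Banach $B_n$-module is closed, by induction on the length, so it carries its natural topology.

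By Fontaine's extension of Sen theory \cite[Th\'eor\`eme 3.6]{Fon}, a continuous $B^+$-representation of finite length is generated by its finite dimensional $G_K$-stable $K$-subspaces fixed by $\ker(\chi)$. So $\Gamma$ is generated by a weight module $D\subset\Gamma$. The map $D\otimes_K\cO_n\to M^\vee\otimes A\otimes\cO_n$ is surjective modulo $t$ by Theorem \ref{Thm-Simpson}, and hence surjective.
\end{proof}

\begin{prop}\label{Prop-resolution}
Let $X$ be projective or affinoid, and let $M$ be a $\bB_n$-local system framed by $D$. Then $M$ is a quotient of a lattice in $(D^\vee)^{\oplus k}\otimes_K\bB$ for some $k$.
\end{prop}
\begin{proof}
For $a\geq0$, put
\[Q_a=t^{-a}I^a/t^{-a}I^{a+n}\ \subset\ R_a=t^{-a}\cO\bB_{\dR}^+/t^{-a}I^{a+n}.\]
In the coordinates (\ref{Equ-local}), $Q_a$ is the submodule $\oplus_Jt^{\max(0,|J|-a)}\bB_nY^J$ of $\cO_n$. Thus $\cO_n=\cup_aQ_a$, and both $Q_a$ and $R_a/Q_a$ are elementary.

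Dualising the framing, we get maps
\[M\to M\otimes\cO_n\to D^\vee\otimes A\otimes\cO_n.\]
The first has local retractions, given by $Y_i\mapsto0$. So has the second, being dual to a surjection of finite locally free $\cO_n$-modules. By quasi-compactness, the image of $M$ lies in $D^\vee\otimes A\otimes Q_a$ for some $a$.

Choose a sub-bundle embedding $A\subset A'$ and a finite dimensional subspace $W\subset\rH^0(X,A')$ which generates the jets of $A'$ of order $a+n-1$. One can take $A'=A$ if $X$ is affinoid, and a direct sum of copies of a sufficiently ample twist of $A$ if $X$ is projective. The map
\[W\otimes_K\bB^+\to A'\otimes\cO\bB_{\dR}^+/I^{a+n}\]
is surjective, because modulo $t$ it is the base change to $\OX$ of the Taylor expansion map. So we have a surjection
\[P=D^\vee\otimes_KW\otimes_Kt^{-a}\bB^+\longrightarrow R=D^\vee\otimes A'\otimes R_a.\]
Now $M$ is locally a direct summand of $Q=D^\vee\otimes A'\otimes Q_a\subset R$. Hence $R/Q$ and $Q/M$ are elementary. Applying Lemma \ref{Lem-elementary} twice, we find that the preimage of $M$ in $P$ is a lattice in $P[1/t]$. It maps onto $M$.
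\end{proof}

\section{Generic modifications on the Fargues--Fontaine curve}

The aim of this section is the following theorem.

\begin{thm}\label{Thm-admissible}
Let $X$ be a quasi-compact smooth rigid space over $K$, let $D$ be a weight module, and let $\Lambda$ be a lattice in $D\otimes_K\bB$. Then $\Lambda$ is a direct summand of $\bL\otimes\bB^+$ for some $\Qp$-local system $\bL$ on $X$. If $D$ is of Tate type, then $\bL$ can be chosen de Rham, with trivial connection on $D_{\dR}(\bL)$.
\end{thm}

\subsection{Counting parameters}

Fix a finite Galois extension $E\neq\Qp$ of $\Qp$ inside $\bar K$. The letters $F,F',F_i$ denote complete algebraically closed extensions of $C$. We write $B^+(F)$ and $B_m(F)$ for their period rings, and $\mathcal Y_F$ for the Fargues--Fontaine curve attached to $F^\flat$ and $E$. It is the base change to $E$ of the curve for $\Qp$. So the untilt $F$ gives one point $\infty_\sigma$ of $\mathcal Y_F$ for each $\sigma\in\mathrm{Gal}(E/\Qp)$, with completed local ring $B^+(F)$. Put $\infty=\infty_{\id}$ and fix some $\tau\neq\id$.

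We recall the following facts from \cite{FF}. Every vector bundle on $\mathcal Y_F$ is a direct sum of stable bundles $\cO(\lambda)$, and is therefore isomorphic to one pulled back from $\mathcal Y_C$. Semi-stable bundles of degree zero are trivial. The complement of $\infty_\tau$ is the spectrum of a principal ideal domain. This ring maps onto the quotient $B_m(F)$ of the local ring at $\infty$, since $\rH^1(\mathcal Y_F,\cO(k))=0$ for $k\geq0$.

For $F'\subset F$, let $d(F/F')$ be the transcendence degree of the residue field extension plus $\dim_{\mathbb Q}(|F^\times|/|F'^\times|)$. This number is additive in towers, and it is unchanged by tilting, by completion and by algebraic extensions. By Abhyankar's inequality, adjoining $k$ elements increases it by at most $k$. We say that an object over $F$ has {\bf at most $k$ parameters over $F'$} if it is defined over an intermediate field $F''$ with $d(F''/F')\leq k$.

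\begin{lem}\label{Lem-parameters}
Let $C\subset F'\subset F$.

$(1)$ Every element of $B_m(F)$ has the form $\sum_{i<m}\log[\epsilon_i]\,t^i$ with $\epsilon_i\in1+\mathfrak m_{F^\flat}$. It lies in $B_m(F')$ if and only if all $\epsilon_i$ lie in $F'^\flat$.

$(2)$ If $N$ is a $B^+(F')$-module of finite length $k$, every element of $N\otimes B^+(F)$ has at most $k$ parameters over $F'$.

$(3)$ If a vector bundle on $\mathcal Y_C$ has degree $\delta$ and slopes in $[0,1]$, each of its sections over $\mathcal Y_F$ has at most $\delta$ parameters over $C$.
\end{lem}
\begin{proof}
The homomorphism $1+\mathfrak m_{F^\flat}\to F$ given by $\epsilon\mapsto\log[\epsilon]\bmod t$ is surjective, and its kernel $\Qp(1)$ lies in $C^\flat$. The same holds for $F'$. This gives $(1)$ by induction on $m$. For $(2)$, write $N$ as a direct sum of cyclic modules. For $(3)$, the sections of $\cO$ are constant. For coprime integers $0<a\leq b$, the sections of $\cO(a/b)$ are in bijection with $(\mathfrak m_{F^\flat})^a$, functorially in $F$ \cite[Proposition II.2.5]{FS}.
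\end{proof}

\subsection{The geometric case}

Fix integers $w,m\geq1$, $1\leq r\leq wm$ and $h>w^2m$. Let $\cE$ be a semi-stable bundle on $\mathcal Y_C$ of rank $h$ and degree $-r$. For any bundle $\cQ$, write $\cQ_m=\cQ/\cQ(-m\infty)$.

Suppose that $g:B_m(F)^w\to\cE_m\otimes B_m(F)$ is injective and that $N\subset B_m(F)^w$ is a submodule of length $r$. Let $\cE(g,N)$ be the preimage of $t^{-m}g(N)$ in $\cE(m\infty)$. It is a vector bundle of degree zero on $\mathcal Y_F$.

\begin{prop}\label{Prop-generic}
There are a field $F_0$ and a split injection $g:B_m(F_0)^w\to\cE_m\otimes B_m(F_0)$ such that $\cE(g,N)$ is semi-stable for every $F\supset F_0$ and every submodule $N\subset B_m(F)^w$ of length $r$.
\end{prop}
\begin{proof}
Let $F_0^\flat$ be the completed algebraic closure of a rational function field over $C^\flat$ in $whm$ variables $z_{abi}$, with a Gauss norm of radius less than $1$. Then $d(F_0/C)=whm$. Fix a basis of $\cE_m$, and let $g$ be the $h\times w$ matrix with entries $\sum_{i<m}\log[1+z_{abi}]\,t^i$.

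Let $F\supset F_0$, and let $q:\cE\to\cQ$ be a surjection of vector bundles on $\mathcal Y_F$, where $\cQ$ has rank $j$, degree $-e$ and only negative slopes. Let $s$ be the length of $S=\ker(qg:B_m(F)^w\to\cQ_m)$. We claim that
\begin{equation}\label{Equ-count}
js\leq jr-he+w^2m.
\end{equation}
Identify $\cQ$ with a bundle pulled back from $\mathcal Y_C$. Its slopes are at least $-r/h$, so $\cE^\vee\otimes\cQ$ has slopes in $[0,1]$. The degree of this bundle is $jr-he$. The module $S$ is generated by $w$ elements of $B_m(F)^w$. By Lemma \ref{Lem-parameters}, the pair $(q,S)$ comes from a pair $(q_1,S_1)$ over a subfield $F_1$ with
\[d(F_1/C)\leq jr-he+w^2m.\]
Over $B_m(F_1)$, consider the map
\[\Hom(B_m(F_1)^w,\cE_m)\to\Hom(S_1,\cQ_m),\qquad f\mapsto q_1f|_{S_1}.\]
It is surjective, because $q_1$ is surjective and the free module $\cQ_m$ is injective. Its target has length $js$, so its kernel has length $whm-js$. The matrix $g$ lies in the base change of this kernel to $F$. Hence $g$ is defined over some $F_2\supset F_1$ with $d(F_2/F_1)\leq whm-js$. But $F_2$ contains $F_0$ by Lemma \ref{Lem-parameters} $(1)$. Therefore
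\[whm\leq d(F_2/C)\leq(jr-he+w^2m)+(whm-js),\]
which is (\ref{Equ-count}).

For $q=\id$, the claim gives $hs\leq w^2m<h$. So $g$ is injective, and it is split since its source is an injective module.

Now suppose that $\cE(g,N)$ is not semi-stable. Then it has a quotient bundle $\cQ'$ of rank $0<j<h$ with only negative slopes. Let $q:\cE\to\cQ$ be the surjection onto the image of $\cE$ in $\cQ'$. Then $\cQ$ has rank $j$ and only negative slopes, and its degree $-e$ satisfies $e\geq1$. The module $qg(N)\cong\cQ'/\cQ$ has length $\deg(\cQ')+e\leq e-1$. So $s\geq r-e+1$, and (\ref{Equ-count}) gives
\[h\leq e(h-j)+j\leq w^2m,\]
contrary to the choice of $h$.
\end{proof}

\subsection{The arithmetic case}

To introduce a Galois action, we first find a representation which agrees with $D$ at $\infty$ and is trivial at the other points $\infty_\sigma$.

\begin{lem}\label{Lem-LT}
Assume that $K=E$, and let $D$ be a weight module. There are a finite extension $K'/K$ and an $E$-linear representation $U$ of $G_{K'}$ with $G_{K'}$-equivariant isomorphisms
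\[U\otimes_{E,\id}B^+\cong D\otimes_EB^+,\qquad U\otimes_{E,\sigma}B^+\cong(B^+)^{\dim D}\quad(\sigma\neq\id).\]
\end{lem}
\begin{proof}
Let $\ell:G_K\to E$ be the logarithm of a Lubin--Tate character of $E$. This character has Hodge--Tate weight $1$ at $\id$ and $0$ at the other embeddings \cite[Chapter III, Appendix]{Ser}. So the cocycles $\ell-\log\chi$ and $\sigma\ell$ for $\sigma\neq\id$ are coboundaries in $C$. Since $\rH^1(G_K,tB^+)=0$ by Tate's theorem, they have the form $g\mapsto g(b_\sigma)-b_\sigma$ with $b_\sigma\in B^+$. After passing to an open subgroup, we may subtract elements of $\bar K$ from the $b_\sigma$ and so make their images in $C$ arbitrarily small.

An open subgroup acts on $D$ by $\exp(\log\chi(g)\Theta)$ for some $\Theta\in\End_E(D)$. Shrinking it further, let $U$ be the space $D$ with the action $\exp(\ell(g)\Theta)$. The series $\exp(b_\sigma\,\sigma(\Theta))$ converge in every $B_n$, because $b_\sigma$ is there the sum of a small element and a nilpotent one. They define the required isomorphisms.
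\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm-admissible}]
We may enlarge $K$. Indeed, for $f:X_{K'}\to X$, the module $\Lambda$ is a direct summand of $f_*f^*\Lambda$, and $f_*(\bL\otimes\bB^+)=f_*\bL\otimes\bB^+$. Moreover, $f_*$ preserves de Rham local systems with trivial connection. So we assume that $K=E$, that $X$ is connected and that $D\neq0$.

After a Tate twist of $D$, we have $\Lambda_0\subsetneq\Lambda\subset t^{-m}\Lambda_0$ for some $m$, where $\Lambda_0=D\otimes_K\bB^+$. Fix a basis of $D$ and put $w=\dim D$. An $F$-point $x$ of $X_C$ gives a submodule $N_x=t^m\Lambda_x/t^m\Lambda_{0,x}$ of $B_m(F)^w$. Its length is the $t$-adic valuation of the determinant of $\Lambda_0\subset\Lambda$. This determinant is a unit of $\bB$, so the length is a constant $r$.

Choose $h>w^2m$. Take $K'$ and $U$ as in Lemma \ref{Lem-LT}, and put $U_h=U\oplus E^{h-w}$ and $\cU=U_h\otimes_E\cO_{\mathcal Y}$. The completed stalks of $\cU$ at $\infty$ and $\infty_\tau$ are equivariantly identified with $(D\otimes B^+)\oplus(B^+)^{h-w}$ and $(B^+)^h$. For $\mu\in\mathbb Z^h$ and $\gamma\in\GL_h(B^+(F))$, let $\cU(\gamma,x)$ be the modification of $\cU$ on $\mathcal Y_F$ with completed stalks
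\begin{equation}\label{Equ-stalks}
\Lambda_x\oplus B^+(F)^{h-w}\ \text{ at }\infty,\qquad\gamma t^\mu B^+(F)^h\ \text{ at }\infty_\tau.
\end{equation}
Call $\gamma$ {\bf good} if $\cU(\gamma,x)$ is trivial for all points $x$ of $X_C$ with values in extensions of $F$.

\medskip
\noindent{\it Step 1: for some $\mu$, there is a good $\gamma$ over $F_0$.} Take $(\cE,F_0,g)$ as in Proposition \ref{Prop-generic}, and write $\mathcal Y_{F_0}\setminus\{\infty_\tau\}=\mathrm{Spec}(R)$. As $R$ is a principal ideal domain, there is an isomorphism $\iota:\cU\cong\cE$ over $R$. The group $\SL_h(B_m(F_0))$ is generated by elementary matrices, so it is a quotient of $\SL_h(R)$. Since $w<h$, it acts transitively on split injections $B_m(F_0)^w\to B_m(F_0)^h$. We can therefore change $\iota$ so that its restriction to $D\otimes B_m(F_0)$ at $\infty$ equals $g$. By the theory of elementary divisors, the completed stalk of $\iota^{-1}\cE$ at $\infty_\tau$ has the form $\gamma t^\mu B^+(F_0)^h$. Then $\cU(\gamma,x)\cong\cE(g,N_x)$ for all $x$, so $\gamma$ is good. We fix this $\mu$.

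\medskip
\noindent{\it Step 2: there is a good $\gamma$ in $\GL_h(\bar K)$.} Take $k>\max|\mu_i-\mu_j|$. The lattice $\gamma t^\mu(B^+)^h$ only depends on $\gamma$ modulo $t^k$. By Lemma \ref{Lem-parameters} $(1)$, we may thus assume that the good matrix of Step 1 has entries $\sum_{i<k}\log[1+y_{abi}]\,t^i$ with $y_{abi}\in\mathfrak m_{F_0^\flat}$.

Let $T$ be the affinoid perfectoid space over $C$ whose tilt is the perfection of a closed polydisc of dimension $h^2k$ and radius less than $1$, large enough to contain the point $y=(y_{abi})$. The same formula defines a matrix $\gamma_T$ over $\bB^+(T)$. Write $\Delta$ for its determinant modulo $t$. Choose $c\in|C^\times|$ with $c<|\Delta(y)|$, and let $T'$ be the rational subset $\{|\Delta|\geq c\}$. Let $\widetilde X\to X_C$ be an affinoid perfectoid pro-\'etale cover, and put $S=\widetilde X\times_CT'$.

Beauville--Laszlo gluing \cite[Theorem 8.9.6]{KL} gives a vector bundle on the relative curve over $S$ with fibres $\cU(\gamma_T,x)$. By semi-continuity of the Harder--Narasimhan polygon \cite[Theorem 7.4.5]{KL}, the points where it is not trivial form a closed subset of the compact Berkovich space of $S$. The image of this subset in the Berkovich space of $T'$ is closed, and it does not contain $y$. Its complement in $\{|\Delta|>c\}$ is therefore a non-empty open subset of a Berkovich polydisc over $C^\flat$, and it consists of good points.

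Classical points are dense in the polydisc. So the good points contain a non-empty open subset of $(1+\mathfrak m_{C^\flat})^{h^2k}$. The map
\[(1+\mathfrak m_{C^\flat})^k\to B_k,\qquad(\epsilon_i)\mapsto\sum_{i<k}\log[\epsilon_i]\,t^i\]
is a continuous linear surjection of $\Qp$-Banach spaces, hence open. Thus the good matrices over $C$ contain a non-empty open subset of $\mathrm M_h(B_k)$. By a theorem of Colmez \cite{Col}, $\bar K$ is dense in $B_k$. This proves Step 2.

\medskip
\noindent{\it Step 3: the local system.} Enlarge $K'$ so that the good matrix $\gamma$ lies in $\GL_h(K')$. On $X_{K'}$, we have $U_h\otimes_{\Qp}\bB=\oplus_\sigma U_h\otimes_{E,\sigma}\bB$. Let $\Xi$ be the lattice whose components are $\Lambda\oplus(\bB^+)^{h-w}$ at $\id$, $\gamma t^\mu(\bB^+)^h$ at $\tau$, and $(\bB^+)^h$ elsewhere. For every affinoid perfectoid object of $X_{K',\proet}$, modify $U_h\otimes_{\Qp}\cO$ along $\Xi$ on the relative curve for $\Qp$. The geometric fibres of the result are the direct images of the bundles $\cU(\gamma,x)$, so they are trivial.

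The functor $\bL\mapsto\bL\otimes\cO$ is an equivalence from $\Qp$-local systems to vector bundles on the relative curve with trivial geometric fibres (\cite{KL}, \cite[Corollary II.2.20]{FS}). We obtain a local system $\bL$ on $X_{K'}$ with $\bL\otimes\bB^+\cong\Xi$, and $\Lambda$ is a direct summand of $\Xi$.

If $D$ is of Tate type, then $\bL\otimes\bB$ is a free $\bB$-module. In particular, the stalks of $\bL$ at classical points are de Rham. So $\bL$ is de Rham by \cite[Theorem 3.9]{LZ}, and the connection on $D_{\dR}(\bL)$ is trivial.
\end{proof}

\section{Proofs of the main results}

\subsection{The case of $\Qp$-local systems}

\begin{proof}[Proof of Theorem \ref{Intro-main}]
By Lemma \ref{Lem-framed} and Proposition \ref{Prop-resolution}, $M$ is a quotient of a lattice in some $D\otimes_K\bB$. So $(1)$ follows from Theorem \ref{Thm-admissible}.

In $(2)$, the condition is necessary by Lemma \ref{Lem-splitting} $(1)$. Conversely, a lifting of $M$ to $\bB_{2n}$ is again a quotient of a lattice in some $D\otimes_K\bB$. By Lemma \ref{Lem-splitting} $(2)$, $M$ is a direct summand of $\Lambda'/t^n$ for another lattice $\Lambda'$ in $D\otimes_K\bB$. Apply Theorem \ref{Thm-admissible} to $\Lambda'$.
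\end{proof}

\begin{proof}[Proof of the equivalences in Theorem \ref{Intro-Higgs}]
By (\ref{Equ-dR}), $(3)$ implies $(2)$. By Lemma \ref{Lem-splitting} $(1)$ and Proposition \ref{Prop-Atiyah}, $(2)$ implies $(1)$.

Assume $(1)$. Then $V(H)$ has a lifting to $\bB_2$ framed by a weight module of Tate type. Apply Proposition \ref{Prop-resolution}, Lemma \ref{Lem-splitting} $(2)$ and Theorem \ref{Thm-admissible} in turn. We get a de Rham local system $\bL$, with trivial connection on $D_{\dR}(\bL)$, such that $V(H)$ is a direct summand of $\bL\otimes\OX$. Now $(3)$ follows from (\ref{Equ-dR}) and the full faithfulness of $V$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Intro-cor}]
$(1)$ We may work over $\bar K$. By Serre duality, the group containing $\at(H,\theta)$ is dual to $\End(H,\theta)$. The value of $\at(H,\theta)$ on $f$ is the class of $\mathrm{tr}(fa_{\alpha\beta})$ in $\rH^1(X,\Omega^1_X)$. By \cite[Proposition 18]{Ati}, this is zero if $f$ is nilpotent, and it is $\pm\deg f(H)$ if $f$ is idempotent. Such elements span any finite dimensional algebra over $\bar K$.

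$(2)$ The group $\mathbb H^2$ vanishes on an affinoid curve.

$(3)$ Choose a field embedding of $\bar K$ into the complex numbers. By \cite[Section 4]{Sim}, $(H,\theta)$ becomes the graded Higgs bundle of a complex variation of Hodge structure. The Rees module of the Hodge filtration, taken modulo $t^2$, is a quantisation. So the Atiyah class vanishes.
\end{proof}

\subsection{The affinoid case}

It remains to produce a $\Zp$-lattice when $X$ is affinoid. Put $R=\cO(X)$. A {\bf filtered trivial connection} is a module $W\otimes_KR$, with $\dim_KW<\infty$, together with a finite decreasing filtration $F^\bullet$ by direct summands which satisfies Griffiths transversality for $\id\otimes d$.

\begin{lem}\label{Lem-opposite}
Every filtered trivial connection $(W\otimes R,F^\bullet)$ is a direct summand of another one, $(W''\otimes R,F''^\bullet)$, for which there is an increasing filtration $G_\bullet$ of $W''$ by $K$-subspaces with
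\[W''\otimes R=F''^{\,i+1}\oplus(G_i\otimes R)\quad\text{for all }i.\]
\end{lem}
\begin{proof}
Let $\cD=\cup_k\cD_{\leq k}$ be the ring of differential operators of $R$. For a finite projective $R$-module $P$, we call the $\cD$-linear maps $\cD\otimes_RP\to R$ {\it functionals}. They correspond to the elements of $P^\vee$. They generate the dual of $\cD_{\leq k}\otimes P$, which is the module of $k$-jets of $P^\vee$. On $W\otimes R$, a functional means an element of $W^\vee$.

Say $F^{b+1}=0$ and $F^a=W\otimes R$. For $i=b,\dots,a$, we shall construct a finite projective module $P_i$ and a tuple of functionals $\varphi_i$ on $(W\otimes R)\oplus N$, where $N=\oplus_j\cD\otimes P_j$. We require that $\Phi_i=(\varphi_b,\dots,\varphi_i)$ restricts to an isomorphism from
\[F^i\oplus N^i,\qquad N^i=\bigoplus_{j\geq i}\cD_{\leq j-i}\otimes P_j,\]
onto its free target. Each $\varphi_i$ is extended by zero to the summands with $j<i$.

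Start with $\Phi_{b+1}=0$, and suppose the construction is done for all indices larger than $i$. Put $Z=F^i\oplus\bigoplus_{j>i}\cD_{\leq j-i}\otimes P_j$. Then $Z=F^{i+1}\oplus N^{i+1}\oplus Z'$, where $Z'$ is the kernel of $\Phi_{i+1}$ on $Z$. Choose functionals generating $Z^\vee$. They define a map $\psi$ to some $R^k$ which is split injective on $Z'$. Let $P_i$ be a complement of $\psi(Z')$ in $R^k$, and let $\varphi_i$ extend $\psi$ by the inclusion $P_i\subset R^k$. Then $\Phi_i$ is bijective on $Z\oplus P_i=F^i\oplus N^i$.

Finally, choose a finite dimensional space $W'^\vee$ of functionals on $N$ which contains the components of all $\varphi_i|_N$ and generates $(N^a)^\vee$. The $\cD$-linear map $N\to W'\otimes R$ is split injective on $N^a$. Put $F'^i=N^i$ for $i\geq a$ and $F'^{a-1}=W'\otimes R$. This is a filtered trivial connection. Let $W''=W\oplus W'$ and $F''=F\oplus F'$. Each $\Phi_i$ is induced by a $K$-linear map on $W''$. Take $G_i=\ker\Phi_{i+1}$ for $a-1\leq i\leq b$, and $G_{a-2}=0$.
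\end{proof}

\begin{proof}[End of the proof of Theorem \ref{Intro-Higgs}]
Assume that $\at(H,\theta)=0$. We have shown that $(H,\theta)$ is a direct summand of the graded Higgs bundle of a filtered trivial connection $(W\otimes R,F^\bullet)$. By Lemma \ref{Lem-opposite}, we may assume that there is a constant filtration $G_\bullet$ opposite to $F^\bullet$. Then $F^\bullet$ has a single jump on $\gr^G_iW\otimes R$, in degree $i$. By \cite[Theorem 7.6]{Sch},
\[\Lambda=\Fil^0(W\otimes_K\cO\bB_{\dR})^{\nabla=0}\]
is a lattice in $W\otimes_K\bB$. This construction is exact, so $G_\bullet$ filters $\Lambda$ with graded pieces $\gr^G_iW\otimes t^{-i}\bB^+$.

Put $U=\oplus_i\Qp(-i)^{\dim\gr^G_iW}$. A basis of $W$ adapted to $G_\bullet$ identifies $U\otimes_{\Qp}\bB$ with $W\otimes_K\bB$. The modification of $U\otimes\cO$ along $\Lambda$ is a successive extension of bundles $\Qp(-i)\otimes\cO$ on the relative Fargues--Fontaine curve. Its geometric fibres are therefore trivial. It defines a local system $\bL$ which is a successive extension of Tate twists of $\Qp$ and satisfies $\bL\otimes\bB^+\cong\Lambda$. So $\bL$ is de Rham, with $D_{\dR}(\bL)=(W\otimes R,F^\bullet)$.

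As $X$ is quasi-compact and separated, $\rH^1(X_{\proet},\mathbb T[\frac1p])=\rH^1(X_{\proet},\mathbb T)[\frac1p]$ for every $\Zp$-local system $\mathbb T$. Hence an extension of $\Qp$-local systems with $\Zp$-lattices has a $\Zp$-lattice. In particular, $\bL$ has one.
\end{proof}

\end{document}
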